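# The Multivariate Root Finding Problem: Minimax Rates in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study sequential root finding for a regression function $f:\mathbb R^d\to\mathbb R^d$ under the classical zero-crossing condition $\langle f(x),x-\theta\rangle>0$. We determine the minimax rate, up to logarithmic factors, for every dimension $d$ and every Hölder exponent $s>0$. The optimal residual after $n$ noisy observations is $n^{-s/(2s+\kappa_d)}$, where
$$
\kappa_1=\kappa_2=0,\qquad \kappa_3=\tfrac23,\qquad \kappa_4=\tfrac67,\qquad \kappa_d=\frac{2(d-3)}{d-1}\quad(d\ge5).
$$
The parametric rate of scalar bisection therefore extends to the plane and to no higher dimension. The effective dimension $\kappa_d$ nevertheless stays below two, and the optimal procedure improves polynomially on the stochastic extragradient guarantee in every fixed dimension. When $|f(x)|\gtrsim|x-\theta|^\gamma$ near the root and $\gamma\ge s$, the minimax estimation error is $n^{-1/\{2\gamma+\kappa_d(\gamma/s-1)\}}$. One procedure attains both rates without knowing $s$ or $\gamma$. The upper bounds require only finite noise variance. The lower bounds hold for Gaussian noise and all randomized sequential designs.

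## 1 Introduction

Robbins and Monro (1951) posed the problem of locating the root $\theta$ of a regression function from observations
$$
Y_i=f(X_i)+\xi_i,\qquad i=1,\dots,n, \tag{1.1}
$$
where each design point $X_i$ is chosen from the preceding data. For $f:\mathbb R^d\to\mathbb R^d$, their zero-crossing condition reads
$$
\langle f(x),x-\theta\rangle>0\qquad\text{for all }x\ne\theta. \tag{1.2}
$$
Conditions of this kind underlie the consistency theory of multivariate stochastic approximation (Blum, 1954; Gladyshev, 1965). In optimization, the nonstrict form of (1.2) is called the Minty condition. It requires neither monotonicity nor a potential function.

For $d=1$, Yu, Banerjee and Ritov (2025) showed that sequential-test bisection (STB) improves on the Robbins–Monro recursion. If $|f(x)|\gtrsim|x-\theta|^\gamma$, it attains the minimax error $\widetilde O(n^{-1/(2\gamma)})$ without knowing $\gamma$. In effect, it reaches the region where $|f|$ has order $n^{-1/2}$. Their multivariate extension concerns level sets of a scalar response. We ask how well a system of $d$ equations can be solved under the same zero-crossing condition.

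**Rate of convergence.** For Lipschitz $f$, extragradient versions of stochastic approximation guarantee a residual of order $n^{-1/4}$. A two-point argument gives the lower bound $n^{-1/2}$. Two results suggest that the latter could be the answer in fixed dimension. It is attained, up to logarithms, when $f$ is monotone (Chen and Luo, 2024). Without noise, a cutting-plane method under (1.2) needs only polylogarithmically many evaluations (Anagnostides et al., 2025). We show that $n^{-1/2}$ is the answer only for $d\le2$, and that $n^{-1/4}$ is not the answer in any fixed dimension.

**Flat roots.** Efficiency theory for stochastic approximation assumes a nonsingular derivative at $\theta$. Without that assumption, we show that the optimal error for $d\ge3$ can depend on smoothness as well as on signal strength.

| Method | $d=1$ | $d=2$ | $d=3$ | $d=4$ | $d\ge5$ |
|---|---|---|---|---|---|
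| Stochastic extragradient | $1/4$ | $1/4$ | $1/4$ | $1/4$ | $1/4$ |
| Fixed-point search with repeated measurements | $1/2$ | $1/3$ | $1/4$ | $1/5$ | $1/(d+1)$ |
| **Slice-and-cut (Theorem 3)** | $1/2$ | $1/2$ | $3/8$ | $7/20$ | $\frac{d-1}{4d-8}$ |
| **Minimax lower bound (Theorem 6)** | $1/2$ | $1/2$ | $3/8$ | $7/20$ | $\frac{d-1}{4d-8}$ |

*Table 1. Exponent $r$ in the residual rate $n^{-r}$ for Lipschitz $f$ satisfying (1.2). Logarithmic factors are omitted.*

*Main contributions.* We introduce *slice-and-cut search*, which alternates between locating a zero in a thin slice and making one precise measurement there. Theorem 3 shows that it attains the residual $\widetilde O(n^{-s/(2s+\kappa_d)})$, with $\kappa_d$ as in the abstract. Dimension four needs an additional randomized step. Theorem 4 makes the procedure adaptive and bounds its estimation error. Theorem 6 proves matching lower bounds in every dimension.

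The exponents come from a balance of two costs. In suitable units, suppose the root lies in a ball of radius $w$ and within distance $\rho$ of a $k$-dimensional affine subspace. Progress along that subspace requires a zero of the transverse components of $f$, which costs $\rho^{d-k-1}$ coarse measurements. It also requires one measurement of relative precision $\rho/w$, which costs as much as $(w/\rho)^2$ coarse ones. Balancing these terms gives $\kappa_3$ when $k=1$, and gives $\kappa_d$ for $d\ge5$ when $k=2$. For the lower bounds, we hide a hard fixed-point problem in such a thin region. A reflection then enforces (1.2) at a random root, and changes the function too little to be detected.

***Organization.*** Section 2 reviews related work, and Section 3 describes the procedure. Section 4 states the upper and lower bounds. The Appendix contains all proofs.

### 1.1 Notations

We write $|\cdot|$ for the Euclidean norm, $B(x,r)$ for a closed ball and $\Pi_W$ for orthogonal projection. Positive and negative parts are $t_\pm=\max(\pm t,0)$. With $p=\lceil s\rceil-1$, the Hölder seminorm is
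$$[f]_s=\sup_{x\ne x'}\|D^pf(x)-D^pf(x')\|/|x-x'|^{s-p}.$$
The tent function is $\varphi(z)=\prod_i(1-|z_i|)_+$. Its integer translates sum to one. Constants $C$ may change between lines and depend only on $d$ and $s$ unless stated otherwise. The notation $\widetilde O$ omits such constants and fixed powers of logarithms.

## 2 Related work

*Stochastic approximation.* Extragradient methods reach residual $\epsilon$ with $\widetilde O(\epsilon^{-4})$ observations under pseudomonotonicity, the Minty condition or its weak form (Iusem et al., 2017; Diakonikolas et al., 2021; Alacaoglu and Kim, 2026). Zhang et al. (2026) report a matching lower bound for the larger weak Minty class. For gradients of convex functions, rates at flat roots are studied by Ramdas and Singh (2013) and Zhu et al. (2016). We know of no earlier minimax rate under (1.2) in any fixed dimension $d\ge2$.

*Cutting planes and fixed points.* Anagnostides et al. (2025) observed that the ellipsoid method can stall under the Minty condition when its localization set becomes thin. Their remedy gives a separation margin of order $\epsilon^2$, which takes order $\epsilon^{-4}$ noisy observations to resolve. We instead solve a fixed-point problem in the thin directions by bisection on the topological degree (Kearfott, 1979; Chen and Deng, 2008). On a grid of side $N$ in dimension $m$, about $N^{m-1}$ exact queries suffice. This many are needed even with randomization (Chen and Teng, 2007). Encoding paths in vector fields goes back to Hirsch et al. (1989).

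*Local search.* Our four-dimensional procedure follows Aldous (1983) in combining random sampling with path following. Lemma 9(i) is a Gaussian analogue of the relational adversary bound of Aaronson (2006). Our constructions for $d=3,4$ draw on multiscale unpredictable paths (Häggström and Mossel, 1998), their use in lower bounds (Bubeck and Mikulincer, 2020), and folded paths (Zhang, 2006). Resampling beyond a random breakpoint appears in Aaronson (2006) and in Ou et al. (2026), who study noiseless stationary points in fixed dimension. In our setting a whole random surface is resampled in a wedge attached to the root.

## 3 Slice-and-cut search

Suppose that $|\theta|\le R$, $[f]_s\le L$, the noise covariance is at most $\sigma^2I$, and the target residual is $\epsilon\le\sigma$. Choose a mesh $h\le C^{-1}(\epsilon/L)^{1/s}$ and replace $f(x)$ by $3f(hx)/\epsilon$. In these units, $[f]_s$ is below any prescribed constant, the root lies in a ball of radius $w=R/h$, and the goal is $|f(x)|\le3$. Put $\alpha=1/100$. The procedure uses two operations.

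A **measurement** of precision $\eta\le1$ estimates $f(x)$ to within $\eta$. The coordinatewise median of means does this with failure probability $\delta'$ using $C(\sigma/\epsilon)^2\eta^{-2}\log(2/\delta')$ observations. We call $\eta^{-2}$ its *cost*.

A **probe** at $v$ measures $f$ on a translate of a fixed interpolation set for polynomials of degree $p$, and forms the interpolant $P_v$. By Taylor's theorem, a small constant precision ensures $|P_v-f|\le\alpha$ on $B(v,d)$. A probe thus has cost $O(1)$. If $|P_v(x)|\le2$ at some $x\in B(v,d)$, the entire procedure *halts* and outputs $x$. Otherwise,
$$
|f|\ge1\quad\text{and}\quad\Big|\frac{P_v}{|P_v|}-\frac f{|f|}\Big|\le\alpha\qquad\text{on }B(v,d). \tag{3.1}
$$
Continuity and (1.2) imply $f(\theta)=0$, so a probe within distance $d$ of $\theta$ halts. In Lemmas 1, 2 and 7 and in Appendix B, all measurements are assumed to achieve their precision.

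### 3.1 Within-stage cut

The first lemma replaces the scalar sign test. The second iterates it, adding one thin direction at a time.

**Lemma 1 (Cut).** *Let $W$ be a subspace of dimension $m<d$, and let $V=W^\perp$, $c\in\mathbb R^d$, $\rho\ge1$ and $w>0$. At cost $\widetilde O(\rho^{(m-1)_+}+(w/\rho)^2)$, one either halts or obtains a unit vector $q\in V$ such that*
$$
|\Pi_W(\theta-c)|\le\rho\ \text{ and }\ |\Pi_V(\theta-c)|\le w\quad\Longrightarrow\quad\langle q,\theta-c\rangle\le\rho.
$$

**Lemma 2 (Thinning).** *Let $B$ be a ball of radius $w$, let $1\le\rho\le w$ and $1\le j\le d$, and put $C_1=(3d)^d$. At cost $\widetilde O(\rho^{(j-2)_+}+(w/\rho)^2)$, one either halts or obtains an affine subspace $\mathcal L$ of codimension $j$ such that $\theta\in B$ implies $\operatorname{dist}(\theta,\mathcal L)\le C_1\rho$.*

> **Algorithm 1.** Search$(B)$, for a ball $B$ of radius $w$.
>
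> 1. If $w\le(2C_1)^3$, probe every integer point within distance $d$ of $B$ and return.
> 2. If $d\le3$, apply Lemma 2 with $j=d$. Use $\rho=w/(2C_1)$ for $d\le2$ and $\rho=w^{2/3}$ for $d=3$. Call Search on the ball of radius $C_1\rho$ about the resulting point.
> 3. If $d\ge4$, apply Lemma 2 with $j=d-1$ and $\rho=w^{2/(d-1)}\wedge w^{1/2}$. Cover the part of $B$ within $C_1\rho$ of the resulting line by $O(w/\rho)$ balls of radius $\rho$. Call Search on each.

This algorithm attains the optimal exponent for $d\ne4$. For $d=4$ it is a subroutine of the procedure in Appendix B.

## 4 Convergence theory

**Assumption 1.**

1. Given the past and $X_i$, the error $\xi_i$ has mean zero and covariance at most $\sigma^2I$, with $\sigma$ known.
2. The function $f:\mathbb R^d\to\mathbb R^d$ satisfies (1.2) for some $\theta$ with $|\theta|\le R$.
3. For some $s>0$, $[f]_s\le L$.

Let $\mathcal F_d(s,L,R)$ be the class defined by the last two conditions, and put $\Lambda=R(L/\epsilon)^{1/s}$.

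**Theorem 3.** *Under Assumption 1, let $0<\epsilon\le\sigma$, $\Lambda\ge2$ and $0<\delta\le1/2$. Slice-and-cut search uses at most*
$$
C\,\frac{\sigma^2}{\epsilon^2}\,\Lambda^{\kappa_d}\log^C(\Lambda/\delta)
$$
*observations and returns $\widehat\theta$ with $|f(\widehat\theta)|\le\epsilon$ with probability at least $1-\delta$.*

The proof uses only the nonstrict form of (1.2).

### 4.1 Flat roots and adaptation

**Assumption 2 (Local signal lower bound).** For some $c_0,\gamma>0$ and all $x$, $|f(x)|\ge c_0(|x-\theta|\wedge1)^\gamma$.

**Theorem 4.** *Fix $\bar s>0$. There is a procedure that uses at most $n$ observations, depends only on $(d,n,\sigma,\bar s)$, and has the following guarantees with probability at least $1-1/n$ for $n\ge n_0$. Under Assumption 1 with $s\le\bar s$,*
$$
|f(\widehat\theta_n)|\le C\Big(\frac{\log^Cn}{n}\Big)^{s/(2s+\kappa_d)}. \tag{4.1}
$$
*If Assumption 2 also holds, then*
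$$
|\widehat\theta_n-\theta|\le C\Big(\frac{\log^Cn}{n}\Big)^{1/\{2\gamma+\kappa_d(\gamma/s-1)_+\}}. \tag{4.2}
$$
*Here $C$ and $n_0$ depend only on $d$, $\bar s$ and the parameters in the assumptions.*

**Example 5.** If $d\le2$ or $\gamma\le s$, then (4.2) recovers the STB rate $\widetilde O(n^{-1/(2\gamma)})$. For a Lipschitz function with $\gamma=3$, the error exponents in dimensions one through five are $1/6$, $1/6$, $3/22$, $7/54$ and $1/8$. They decrease to $1/10$ as $d\to\infty$.

### 4.2 Minimax optimality

Let $\mathcal A_n$ contain all randomized sequential procedures that use $n$ observations.

**Theorem 6.** *Suppose the errors are independent $\mathcal N(0,\sigma^2I)$ vectors.*

1. *If $\Lambda\ge C$ and $n\le\sigma^2\epsilon^{-2}\Lambda^{\kappa_d}/(C\log^C\Lambda)$, then*
$$
\inf_{\mathcal A_n}\ \sup_{f\in\mathcal F_d(s,L,R)}\mathbb P_f\{|f(\widehat\theta_n)|>\epsilon\}\ge\tfrac34.
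$$
2. *Let $\gamma\ge s$, and let $L/c_0$ exceed a constant depending on $(d,s,\gamma)$. Take the supremum over the members of $\mathcal F_d(s,L,R)$ that satisfy Assumption 2. For all large $n$, with $C$ depending on the model parameters,*
$$
\inf_{\mathcal A_n}\ \sup_f\ \mathbb P_f\Big\{|\widehat\theta_n-\theta|>(Cn\log^Cn)^{-1/\{2\gamma+\kappa_d(\gamma/s-1)\}}\Big\}\ge\tfrac34.
$$

Theorems 3 and 6 match in all of $\sigma$, $\epsilon$, $L$ and $R$, up to logarithmic factors.

## 5 Concluding remarks

Estimating all of $f$ has the rate $n^{-s/(2s+d)}$. Under the zero-crossing condition, solving $f(x)=0$ has the same rate with $d$ replaced by $\kappa_d<2$. For Lipschitz functions, the gain over the extragradient guarantee is polynomial in each fixed dimension and disappears in the limit $d\to\infty$.

We count observations, not arithmetic operations, and our constants grow rapidly with $d$. The exact logarithmic factors remain open, as does the rate when $d$ grows with $n$. We also do not claim that (4.2) is sharp when $\gamma<s$.

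# Appendix

Appendices A and B prove Theorem 3, and Appendix C proves Theorem 4. Appendix D reduces Theorem 6 to the constructions in Appendix E. We use three classical facts.

- *Brouwer degree.* The degree is determined by boundary values, is additive over subdomains, and is invariant under homotopies without boundary zeros. A map of nonzero degree has a zero.
- *John's theorem.* A convex body of dimension at most $d$ lies in the $d$-fold dilate of its largest inscribed ellipsoid.
- *Hopf's theorem.* A continuous map of degree zero from the boundary of an $m$-cube to $\mathbb S^{m-1}$ extends continuously to a map from the cube to $\mathbb S^{m-1}$.

## A Residual rate

**Proof of Lemma 1.** Identify $W$ with $\mathbb R^m$, and put
$$
\widehat f(z)=\sum_{\nu\in\mathbb Z^m}\varphi(z-\nu)P_{c+\nu}(c+z).
$$
Each probe is made once, when first needed. For the analysis, set $P_v=f$ at points never probed. Then $\widehat f$ is continuous and within $\alpha$ of $f(c+\cdot)$. On a lattice face it depends only on the probes in that face.

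Let $\zeta(z)=(|z|-2\rho)_+\wedge1$ and $\Phi=(1-\zeta)\Pi_W\widehat f+\zeta z$. Let $N$ be the least power of two with $N\ge3\rho$. On the boundary of $[-N,N]^m$ we have $\Phi(z)=z$, so the degree is one.

Halve a longest side of the current box and probe the lattice points of the dividing face. Stop if $\Phi$ vanishes on that face. Otherwise both halves have known boundary values, and we keep one of nonzero degree. On reaching a unit cube, probe its vertices. This finds a zero $z$ of $\Phi$ with $O(\rho^{m-1}\log2\rho)$ probes. If $m=0$, simply probe $c$ and take $z=0$.

At the zero, $\zeta(z)<1$, so $|z|\le3\rho$. Moreover $\Pi_W\widehat f(z)=-\lambda z$ with $\lambda\ge0$, and $\lambda=0$ unless $|z|\ge2\rho$. Put $\mu=\lambda|z|$ and $x=c+z$. Measure $f(x)$ with precision $\alpha(1\wedge\rho/w)$, and let $g$ be the projection of the result on $V$. Under the hypotheses on $\theta$,
$$
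0\le\langle f(x),x-\theta\rangle\le-\langle g,\theta-c\rangle+\alpha\rho-\mu\rho+4\alpha\rho.
$$
By (3.1), $1\le|f(x)|\le|g|+\mu+2\alpha$. Therefore
$$\langle g,\theta-c\rangle\le\rho(|g|+7\alpha-1)<\rho|g|.$$
Take $q=g/|g|$. If $g=0$, the hypotheses on $\theta$ are false and any $q$ will do. ∎

**Proof of Lemma 2.** Put $\rho_m=(3d)^m\rho$. For $m=0,\dots,j$ we construct an $m$-dimensional subspace $W$ and a point $c_W\in W$ such that $\theta\in B$ implies $|\Pi_W\theta-c_W|\le\rho_m$. The case $m=0$ is trivial.

Given $m<j$, set $V=W^\perp$ and $K=\Pi_VB$. Let $E$ be the largest ellipsoid in $K$, with center $c_V$. While all its semiaxes exceed $2\rho_m$, apply Lemma 1 with center $c_W+c_V$ and parameters $\rho_m$ and $2w$. Then intersect $K$ with $\{x:\langle q,x-c_V\rangle\le\rho_m\}$ and recompute $E$. If $\theta\in B$, the point $\Pi_V\theta$ is retained.

Each cut removes a fixed fraction of the volume of $E$, and hence of $K$ by John's theorem. The loop therefore ends after $O(\log2w)$ cuts. At that time $K$ lies within $2d\rho_m$ of a hyperplane of $V$. This also holds if $K$ is empty or has empty interior. Add the normal of that hyperplane to $W$ and its offset to $c_W$. Since $\sqrt{1+4d^2}\le3d$, the induction continues. Finally take $\mathcal L=c_W+W^\perp$. ∎

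**Lemma 7.** *Put $\bar\kappa=\kappa_d$ for $d\ne4$ and $\bar\kappa=1$ for $d=4$. On any ball $B$ of radius $w\ge1$, Algorithm 1 has cost $\widetilde O(w^{\bar\kappa})$. It halts if $\theta\in B$.*

**Proof.** If $\theta\in B$, Lemma 2 passes $\theta$ to at least one recursive call, and a probe at the bottom of the recursion halts.

For $d\le3$, each step costs $\widetilde O(w^{\bar\kappa})$ and at least halves the radius. For $d\ge4$, we have $(w/\rho)^2=w^{\bar\kappa}$, $\rho^{d-3}\le w^{\bar\kappa}$ and $\bar\kappa\ge1$. Writing the worst-case cost as $w^{\bar\kappa}t(w)$ gives
$$
t(w)\le C\log^Cw+C(\rho/w)^{\bar\kappa-1}t(\rho)\le C\log^Cw+Ct(\rho).
$$
Since $\rho\le\sqrt w$, the depth is $O(\log\log w)$. Thus $t(w)$ is bounded by a power of $\log w$. ∎

**Proof of Theorem 3.** Take $w\asymp\Lambda$. Use Lemma 7 for $d\ne4$ and Appendix B for $d=4$. With accurate measurements, the procedure halts with probability at least $1-\delta/2$ within cost $\bar T=Cw^{\kappa_d}\log^C(w/\delta)$. Stop it if this cost would be exceeded.

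There are at most $\bar T$ measurements. Give each the failure probability $\delta/(2\bar T)$. Couple the actual run with a run in which every inaccurate measurement is replaced by the exact value. They agree with probability at least $1-\delta/2$. Converting cost to observations completes the proof. ∎

## B Dimension four

We give a procedure that halts with probability at least $1-\delta/2$ at cost $\widetilde O(w^{6/7})$. After translation, $\theta\in Q_0=[0,b^7)^4$, where $b\ge4$ is a power of four and $b^7\asymp w$. We maintain a candidate set $S$, initially $Q_0\cap\mathbb Z^4$. It will always contain $\theta^\circ=\lfloor\theta\rfloor$ until the procedure halts.

The *levels* are the $J=2\log_2b+1$ powers of two $\rho\in[b^2,b^4]$. Put
$$\ell_\rho=\rho^2/b,\qquad A_\rho=\rho^2/b^2.$$
A *cube of level $\rho$* is a half-open dyadic cube of side $\ell_\rho$. The points $\theta$ and $\theta^\circ$ lie in the same cubes.

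*Preparation.* Process the levels in decreasing order. For each cube $Q$ of level $\rho$ that meets $S$, apply Lemma 2 to its circumscribed ball with $j=3$ and width $\rho$. Let $e_Q$ be the direction of the resulting line. Delete the points of $S\cap Q$ farther than $C_2\rho$ from this line, where $C_2=C_1+2$. This retains $\theta^\circ$.

After this step, $S\cap Q$ meets $O(\ell_\rho/\ell)$ dyadic cubes of side $\ell$ for each $\ell\in[\rho,\ell_\rho]$. Apply this at the two levels $b^4$ and $b^{5/2}$. It follows that $S$ meets $O(b^7/\ell_\rho)$ cubes of level $\rho$, both when that level is processed and afterwards. Each cube costs $\widetilde O(\rho+A_\rho)=\widetilde O(A_\rho)$. Since $A_\rho b^7/\ell_\rho=b^6$, the preparation costs $\widetilde O(b^6)$.

*Two cuts.* Put $e=e_{Q_0}$, $W=e^\perp\cong\mathbb R^3$ and $K_0=20C_2$. For $c\in S$, the *sites* are the points of $c+\mathbb Z^3$ in the slice $c+W$. Each site is the center of a closed unit *cell*. Let $\Sigma_\rho(c)$ consist of the sites with $K_0\rho\le|v-c|<2K_0\rho$. On a probed cell, write $u=f/|f|$ and $\widehat u=P_v/|P_v|$. By (3.1), $|\widehat u-u|\le0.01$.

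**Cut I.** Let $c\in S\cap Q$, with $Q$ of level $\rho$. Suppose a probed cell of $\Sigma_\rho(c)$ contains a point $x$ with
$$\langle\widehat u(x),x-c\rangle\le-0.45|x-c|.$$
Measure $f(x)$ with precision $\rho/\ell_\rho$, at cost $A_\rho$. Orient $e_Q$ to have nonnegative inner product with the result. Delete all $c'\in S\cap Q$ with $\langle c'-c,e_Q\rangle\ge0$.

If $\theta^\circ$ were deleted, then $\theta-c=te_Q+y$ with $0\le t\le2\ell_\rho$ and $|y|\le2C_2\rho+2$. Since $|x-c|\ge K_0\rho/2$ and $|f(x)|\ge1$, we would have
$$
\langle f(x),x-\theta\rangle\le|f(x)|\{-0.2K_0\rho+2\rho+2C_2\rho+2\}<0,
$$
contrary to (1.2).

**Cut II.** Suppose a probed cell contains $x\in c+W$ with $|x-c|\le2K_0b^4$ and $|\langle\widehat u(x),e\rangle|\ge0.6$. Orient $e$ so that this inner product is positive. Since $|\Pi_W(x-\theta)|\le Cb^4$, condition (1.2) gives $\langle e,\theta-c\rangle\le Cb^4$. Hence $\langle e,\theta^\circ-c\rangle\ge0$ implies $\theta\in B(c,Cb^4)$.

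Run Algorithm 1 on that ball, at cost $\widetilde O(b^4)$. If it does not halt, delete all $c'\in S$ with $\langle c'-c,e\rangle\ge0$. This retains $\theta^\circ$.

*Exploration from $c$.* Probe the site $c$. Then repeatedly probe an unprobed site whose cell touches that of an active site. After each probe at $v$:

1. If Cut II applies, make it and stop.
2. Otherwise, declare $v$ *active* if $|v-c|<K_0b^2$, or if $\langle\widehat u(x),x-c\rangle\le-0.6|x-c|$ somewhere in its cell.
3. If $v$ is active and belongs to $\Sigma_{b^4}(c)$, make Cut I with $Q=Q_0$ and stop.

Unless the procedure halts, the exploration ends in a cut. Suppose instead that it runs out of sites. Let $U$ be the interior of the union of active cells, a bounded neighborhood of $c$ in the slice.

Every probed cell has $|\langle u,e\rangle|\le0.61$, and hence $|\Pi_Wu|\ge0.79$. Every $x\in\partial U$ lies in a probed inactive cell, so $\Pi_Wf(x)$ is not a nonpositive multiple of $x-c$. The linear homotopy from $\Pi_Wf(x)$ to $x-c$ therefore has no zero on $\partial U$. It follows that $\Pi_Wf$ vanishes in $U$, a contradiction.

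Call a site *inward* if its cell contains $x\ne c$ with $\langle f(x),x-c\rangle\le-\frac12|f(x)||x-c|$. Call $c$ *$\rho$-visible* if at least a fraction $1/A_\rho$ of $\Sigma_\rho(c)$ is inward. Call it *hidden* if it is visible at no level. An active site with $|v-c|\ge K_0b^2$ is inward. An exploration from a hidden point thus uses at most
$$
Cb^6+C\sum_\rho\rho^3/A_\rho=Cb^6+Cb^2\sum_\rho\rho\le C_3b^6
$$
probes.

*Rounds.* In each round, perform the following steps and apply all deletions at the end.

- For every level $\rho$ and every cube $Q$ of that level meeting $S$, draw $c$ uniformly from $S\cap Q$. Probe $A_\rho$ independent uniform sites of $\Sigma_\rho(c)$. Make one Cut I if it applies.
- Draw $c$ uniformly from $S$ and explore from it. Abandon the exploration after $C_3b^6$ probes.

A round costs $\widetilde O(b^6)$. Set $S=\varnothing$ upon halting, and regard halting as a successful cut.

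The hidden points and the $J$ classes of visible points cover $S$. One of these classes, say $G$, has $|G|\ge|S|/(J+1)$. Consider the cubes of the corresponding level, or the single cube $Q_0$ if $G$ is the hidden class. A draw from $G\cap Q$ in the corresponding step produces a cut with probability at least $1-(1-1/A_\rho)^{A_\rho}\ge1/2$, or with probability one for the hidden class.

Order the $g_Q=|G\cap Q|$ points along $e_Q$. Whichever side is deleted, a cut at the $i$th point removes at least $\min(i,g_Q+1-i)$ candidates. These minima sum to at least $g_Q^2/4$. By Cauchy–Schwarz, the expected number of deletions is at least
$$
\sum_Q\frac{g_Q^2}{8|S\cap Q|}\ge\frac{|G|^2}{8|S|}\ge\frac{|S|}{8(J+1)^2}.
$$
Since $\theta^\circ$ survives until halting, the probability of not halting in $k$ rounds is at most $b^{28}\exp\{-k/(8(J+1)^2)\}$. Thus $O(J^2\log(b/\delta))$ rounds suffice. ∎

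## C Adaptation

**Proof of Theorem 4.** Put $J=\lceil\log_2^2n\rceil$, $\epsilon_j=2^{-j}\sigma$ and $x_0=0$. At stage $j=1,\dots,J$, make one trial for each combination of:

- a center in $\{0,x_{j-1}\}$;
- a polynomial degree $p<\bar s$;
- a mesh $h\in\{2^{-1},\dots,2^{-J}\}$;
- a rescaled radius $w\in\{2,4,\dots,2^J\}$.

A trial runs slice-and-cut search with tolerance $\epsilon_j/3$ and failure probability $n^{-2}$. It then estimates $f$ at the output to within $\epsilon_j/3$, with the same failure probability. The output is *accepted* if this estimate has norm at most $2\epsilon_j/3$. Abandon any trial that would use more than $n/(2\lceil\bar s\rceil J^3)$ observations. Let $x_j$ be an accepted output if there is one, and $x_{j-1}$ otherwise. Return $x_J$.

For large $n$, a union bound gives an event of probability at least $1-1/n$ with two properties. Every output accepted at stage $j$ has residual at most $\epsilon_j$. Every trial with valid parameters and enough observations is accepted.

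Suppose $\epsilon_j\ge1/n$, and one of the centers is within $r_j\le R$ of $\theta$. For large $n$, the grids contain valid parameters with $h\asymp\epsilon_j^{1/s}$ and $w\asymp1\vee r_j/h$. By Theorem 3, that trial needs at most
$$
C\epsilon_j^{-2}(1\vee r_j\epsilon_j^{-1/s})^{\kappa_d}\log^Cn
$$
observations. Taking $r_j=R$ shows that every stage with $\epsilon_j^{2+\kappa_d/s}\ge C\log^Cn/n$ accepts. This proves (4.1).

Under Assumption 2, acceptance at stage $j-1$ allows $r_j\le C\epsilon_j^{1/\gamma}$. Use the center $x_{j-1}$ once $\epsilon_{j-1}$ is small, and the center $0$ in the boundedly many earlier stages. By induction, every stage with
$$\epsilon_j^{2+\kappa_d(1/s-1/\gamma)_+}\ge C\log^Cn/n$$
accepts. Assumption 2 converts the resulting residual bound into (4.2). ∎

## D Minimax lower bound

Call $G:\mathbb R^d\to\mathbb R^d$ a *base field* if $|G|\le1$ and its Lipschitz constant is at most a fixed $C_d$. It need not satisfy (1.2). For $x\ne\theta$, put $e(x)=(x-\theta)/|x-\theta|$ and
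$$
a_{G,\theta}(x)=2\langle G(x),e(x)\rangle_-+1-|G(x)|.
$$
Fix a smooth $\zeta:[0,\infty)\to[0,1]$ that vanishes on $[0,2]$ and equals one on $[3,\infty)$.

**Lemma 8 (Planting a root).** *There is a smooth, compactly supported probability density $\phi$ with the following property. For every base field $G$ and every $\theta$, some $F=F_{G,\theta}$ satisfies (1.2) and*
$$
[F]_s\le C_4,\qquad|F(x)|\ge\tfrac13(|x-\theta|\wedge1)^{s\wedge1}, \tag{D.1}
$$
$$
|F-\phi*G|^2(x)\le2(\phi*a_{G,\theta}^2)(x)+C(1\wedge|x-\theta|^{-2}). \tag{D.2}
$$

**Proof.** The vector $G+2\langle G,e\rangle_-e$ is $G$ with any inward radial component reflected. It has norm $|G|$ and a nonnegative radial component. Therefore $G^\sharp=G+a_{G,\theta}e$ satisfies
$$\langle G^\sharp,e\rangle\ge0,\qquad 2^{-1/2}\le|G^\sharp|\le1.$$
On $|x-\theta|\ge1$, it has a Lipschitz constant $C'$ depending only on $d$.

Let $\phi$ be supported in $B(0,r_0)$, where $r_0\le1/20$ and $C'r_0\le1/10$. On $|x-\theta|\ge2$, define $\widetilde G=\phi*G^\sharp+2r_0e/|x-\theta|$. Then $|\widetilde G|\ge1/2$. For $|y|\le r_0$ we have $\langle G^\sharp(x-y),x-\theta\rangle\ge-r_0$, so $\langle\widetilde G(x),x-\theta\rangle\ge r_0$. Set
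$$
F=\zeta(|x-\theta|)\,\widetilde G+\{1-\zeta(|x-\theta|)\}\,|x-\theta|^{s\wedge1}e.
$$
This satisfies (1.2). The two terms have nonnegative inner product, which gives the lower bound in (D.1). The first term has bounded derivatives of all orders. The second is compactly supported, smooth if $s\ge1$, and $s$-Hölder otherwise. Finally, (D.2) follows from Jensen's inequality outside $B(\theta,3)$ and from boundedness inside it. ∎

Fix a procedure. Let $P_g$ be the law of its observations and output when the regression function is $g$ and the noise is $\mathcal N(0,v^2I)$.

**Lemma 9.** *Let $g$ and $g'$ be bounded and measurable.*

(i) *If $|g-g'|^2\le D+D'$ with $D,D'\ge0$, then*
$$
\mathrm{TV}(P_g,P_{g'})^2\le\frac1{2v^2}\Big\{\mathbb E_g\sum_iD(X_i)+\mathbb E_{g'}\sum_iD'(X_i)\Big\}.
$$

(ii) *Let $Z=v^{-2}\sum_i|g-g'|^2(X_i)$. For every event $E$ and $z>0$,*
$$P_{g'}(E)\ge P_g(E)-P_g(Z>z)-\sqrt z/2.$$

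**Proof.** (i) Choose between $g$ and $g'$ by a fair coin. Let $I$ be the mutual information between the coin and the record. Pinsker's inequality gives $I\ge\mathrm{TV}^2/2$.

Let $p,p'$ be the two densities of the history through $X_i$, and put $\pi=p/(p+p')$. Given this history, $Y_i$ carries information at most $\pi(1-\pi)|g-g'|^2(X_i)/(2v^2)$. This follows by comparing both conditional laws with the Gaussian centered at their posterior mean. The density of the history is $(p+p')/2$, and
$$\pi(1-\pi)(p+p')/2\le\min(p,p')/2.$$
Bound the minimum by $p$ against $D$ and by $p'$ against $D'$, and sum over $i$.

(ii) Let $\widetilde P$ use the mean $g'(X_i)$ while the partial sum of $Z$ through step $i$ is at most $z$, and $g(X_i)$ afterwards. Then $\mathrm{KL}(P_g\|\widetilde P)\le z/2$, and $\widetilde P$ agrees with $P_{g'}$ on $\{Z\le z\}$. Apply Pinsker's inequality to $E\cap\{Z\le z\}$. ∎

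Let $w$ be large. Put $k=1$ for $d\le4$ and $k=2$ for $d\ge5$. Write $x=(y,z)\in\mathbb R^k\times\mathbb R^m$, where $m=d-k$. Draw $\vartheta$ uniformly from the centered ball of radius $w$ in $\mathbb R^k$, and set $\theta=(\vartheta,0)$ and $u=|y-\vartheta|$. Direct integration gives, for all $y$ and $r\ge1$,
$$
\begin{aligned}
k=1:&\quad\mathbb E(1\wedge u^{-2})\le2/w,\qquad\mathbb E(1\wedge r/u)\le C(r/w)\log w,\\
k=2:&\quad\mathbb E(1\wedge r^2/u^2)\le C(r/w)^2\log w.
\end{aligned}\tag{D.3}
$$

Write $\iota=Cw^{-\kappa_d}\log^Cw$. Call a nonnegative random function $U$ *small given $\omega$* if $\mathbb E[U(x)\mid\omega]\le I(\omega)$ for all $x$, where $\mathbb EI(\omega)\le\iota$. Up to constants, this property is preserved by finite sums and by convolution with $\phi$. If a law $P$ is determined by $\omega$, Fubini's theorem gives
$$
\mathbb E\int\sum_{i=1}^nU(X_i)\,dP\le n\iota. \tag{D.4}
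$$

**Proposition 10.** *There are random elements $\omega,\omega'$, defined jointly with $\theta$, and base fields $G=G_\omega$, $G'=G_{\omega'}$ such that:*

1. *$\theta$ is independent of $\omega$, and $\theta$ is independent of $\omega'$;*
2. *$|G-G'|^2\le D+D'$, where $D$ is small given $\omega$ and $D'$ is small given $\omega'$;*
3. *$a_{G,\theta}^2$ is small given $\omega'$.*

The proof is in Appendix E.

**Proof of Theorem 6.** We first show that if $n\iota/v^2\le\tau$ for a small constant $\tau$, then some $F=F_{G,\theta}$ has
$$
P_F\{|\widehat\theta_n-\theta|>w/10\}\ge3/4. \tag{D.5}
$$
Let $P=P_{\phi*G}$ and $P'=P_{\phi*G'}$. By Jensen's inequality, $|\phi*G-\phi*G'|^2\le\phi*D+\phi*D'$. Lemma 9(i) and (D.4) give $\mathbb E\,\mathrm{TV}(P,P')\le\sqrt\tau$.

Let $Z=v^{-2}\sum_i|F-\phi*G|^2(X_i)$. By (D.2), (D.3) and Proposition 10, $|F-\phi*G|^2$ is small given $\omega'$. Thus $\mathbb E\int Z\,dP'\le C\tau$, and
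$$\mathbb E\,P(Z>0.01)\le100C\tau+\sqrt\tau.$$
The law $P$ is independent of $\theta$, so $\mathbb E\,P\{|\widehat\theta_n-\theta|>w/10\}\ge0.9$. By Lemma 9(ii), the average of the probability in (D.5) is at least $0.85-100C\tau-\sqrt\tau$. This proves (D.5).

*Part 1.* Take $f(x)=4\epsilon F(x/h)$, with $h=(4C_4\epsilon/L)^{1/s}$ and $w=R/h\asymp\Lambda$. Then $f\in\mathcal F_d(s,L,R)$, and the rescaled noise level is $v=\sigma/(4\epsilon)$. For $w\ge10$, (D.1) shows that the residual is at least $4\epsilon/3$ on the event in (D.5).

*Part 2.* For small $r$, put $\epsilon'=9c_0(4r)^\gamma$, $h=(2C_4\epsilon'/L)^{1/s}$ and
$$w=r/h\asymp(L/c_0)^{1/s}r^{1-\gamma/s}.$$
The hypotheses make $w$ large. Take $f=f_1+f_2$, where
$$
f_1(x)=\epsilon'F(x/h),\qquad f_2(x)=2^{\gamma+1}c_0\,\zeta(|x|/r)\frac{|x|^{\gamma-1}x}{(1+|x|^2)^{\gamma/2}}.
$$
From now on $\theta$ denotes the root of $f_1$, so $|\theta|\le r$.

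We have $[f_1]_s\le L/2$. Since $\gamma\ge s$, we also have $\|D^jf_2(x)\|\le Cc_0(|x|\wedge1)^{s-j}$ for $j=p,p+1$, with $C$ depending on $\gamma$ but not on $r$. Use the bound for $j=p+1$ when $|x-x'|\le(|x|\wedge1)/2$, and the bound for $j=p$ otherwise. This gives $[f_2]_s\le Cc_0\le L/2$.

On the support of $f_2$ we have $|x|\ge2r$, so $\langle f_2,e\rangle\ge|f_2|/2$. Hence $f$ satisfies (1.2), $|f|\ge|f_2|/2$ and $|f|\ge|f_1|/3$. Assumption 2 follows from the bound by $f_2$ when $|x|\ge3r$, and from the bound by $f_1$ and (D.1) when $|x|\le3r$.

The known function $f_2$ can be subtracted from the observations. Thus (D.5) applies with $v=\sigma/\epsilon'$. The error exceeds $r/10$ with probability at least $3/4$ whenever
$$n\le r^{-2\gamma-\kappa_d(\gamma/s-1)}/\{C\log^C(1/r)\}.$$
Solving for $r$ completes the proof. ∎

## E Construction of the base fields

We prove Proposition 10. For $d\le2$, take $G=G'=0$ and $D=D'=0$. Then $a_{G,\theta}=1$, which is small because $\kappa_d=0$.

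For $d\ge3$, take $G(y,z)=(0,g(y,z))$. Since $\theta=(\vartheta,0)$,
$$
a_{G,\theta}\le2\{1\wedge\langle g,z\rangle_-/u\}+1-|g|. \tag{E.1}
$$
Define the Lipschitz map $\chi:\mathbb R^{m-1}\to\mathbb S^{m-1}$ by
$$
\chi(p)=\big(-\cos\{\pi(|p|\wedge1)\},\ \sin\{\pi(|p|\wedge1)\}\,p/|p|\big).
$$
It equals $e_1$ for $|p|\ge1$ and wraps the unit ball once around the sphere.

Write $z=(z_1,z')$. On $z_1\le0$, let $g$ be $\chi$ evaluated at the projection of $z'$ onto the ball of radius $(1+z_1)_+$. This is a Lipschitz unit field. Its last $m-1$ components form a nonnegative multiple of $z'$, and its first component is nonpositive when $z_1\le-1/2$. Hence $\langle g,z\rangle_-\le1$ on this half-space. It remains to define $g$ on $z_1\ge0$, with boundary value $\chi(z')$.

### E.1 Dimensions five and higher

Here $k=2$, $m=d-2$, and $g$ does not depend on $y$. Put $N=\lceil w^{2/(d-1)}\rceil$, $M=N^{m-1}$ and $A=m\lceil\log N\rceil$.

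*A random flow.* Tile the half-space by cubes of side two, called *cells*. Position them so that $\{0\}\times[-1,1]^{m-1}$ is a face, called the *exit*. Group cells into a cubical array of $N^m$ *blocks*, each containing $A^m$ cells. Index the blocks by $\{0,\dots,N-1\}^m$. The exit belongs to the cell $(1,\dots,1)$ of the block $o=(0,\dots,0)$.

The *nodes* are the $M$ blocks whose indices sum to zero modulo $N$. The *route* between two lattice points corrects their coordinates in the order $1,\dots,m$. For a permutation $\omega$ of the nodes, send one unit along the route from $v$ to $\omega(v)$ for each $v\ne o$. Send one unit from $o$ through the exit. The net outflow is one at $\omega(o)$ and zero at every other block.

Call $\omega$ *good* if each block lies on at most $A$ of the $M$ routes $v\to\omega(v)$. The $i$th leg of a route lies in a given row only if $v$ belongs to a specified set of $N^{i-1}$ nodes and $\omega(v)$ belongs to a specified set of $N^{m-i}$ nodes. For uniform $\omega$, the probability that at least $t$ routes do this is at most
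$$\binom{N^{i-1}}t\Big(\frac{N^{m-i}}M\Big)^t\le\frac1{t!}.$$
Thus $\omega$ is bad with probability at most $mN^m/\lceil\log N\rceil!$, which is below $1/M$ for large $w$.

*Spreading the flow over cells.* Let $\omega$ be good. A flux of magnitude $j\le A$ between adjacent blocks is carried by $j$ straight rows of cells. The $i$th row joins the diagonal cells $(i,\dots,i)$ of the two blocks.

Within each block, match the resulting surpluses and deficits of the diagonal cells, and join the matched pairs by routes of cells. Do this so that every cell has zero net outflow, except the cell $(1,\dots,1)$ of $\omega(o)$, which has outflow one. Use a fixed rule that depends only on the fluxes through the faces of the block.

Each diagonal cell is an endpoint of at most $2m+1$ such routes. A row containing a leg of one of them determines one of its endpoints. Hence all fluxes between cells have magnitude at most $2m+2$.

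*From the flow to a field.* For each coordinate direction and each integer $|j|\le2m+2$, fix a Lipschitz map of degree $j$ from a cell face to $\mathbb S^{m-1}$. Require it to equal $e_1$ on the boundary of the face, and everywhere if $j=0$. Put this map on each face that carries flux $j$. On the exit use $\chi$, and orient the sphere so that its outward degree is one.

The degree on the boundary of a cell now equals its net outflow. If this is zero, Hopf's theorem gives a unit-vector extension to the cell. Approximating and normalizing makes the extension Lipschitz. Use the constant extension for constant boundary data. In the exceptional cell, extend linearly along rays from a zero at its center.

Only finitely many cell patterns occur, and their list depends only on $m$. Thus $G_\omega$ is a base field. It has three further properties:

- Its restriction to a block depends only on the fluxes through that block's faces.
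- It has unit norm outside the block $\omega(o)$.
- It satisfies $\langle g,z\rangle_-\le CAN$, because $g=e_1$ in the half-space outside the array.

For bad $\omega$, use the field of the identity permutation.

*The coupling.* Draw a uniform permutation $\omega$ and a uniform node $v$, independently of each other and of $\theta$. Let $\omega'$ exchange the values of $\omega$ at $o$ and $v$. Then $\omega'$ and $v$ are also independent and uniform. Let $E$ be the event that one of the two permutations is bad.

Outside $E$, the fields differ only in blocks on the routes $v\to\omega(v)$ and $v\to\omega'(v)$. Take
$$D=4\cdot\mathbf 1\{z\text{ lies in a block on }v\to\omega(v)\}+4\cdot\mathbf 1_E,$$
and define $D'$ in the same way from $\omega'$. Given a good $\omega$, the first indicator has mean at most $2^mA/M$. Since $M\ge w^{\kappa_d}$, property 2 follows.

The block $\omega(o)=\omega'(v)$ is a uniform node given $\omega'$, so $1-|g|$ is small given $\omega'$. By (D.3), the square of the first term in (E.1) has conditional mean at most $C(AN/w)^2\log w$. Since $(N/w)^2\le4w^{-\kappa_d}$, property 3 follows. ∎

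### E.2 Dimensions three and four

Here $k=1$ and $m=d-1$. Set $\beta_1=1$ for $d=3$, and $(\beta_1,\beta_2)=(1/3,2/3)$ for $d=4$. Put $T=w^{\kappa_d}$ and $b=T^{\beta_1}$. In both cases,
$$
\textstyle\sum_{i=1}^{m-1}\beta_i=1,\qquad w^2=bT^2.
$$

*A folded strip.* In the $(z_1,z_2)$-plane, start at the origin and move to $(4b,0)$. Traverse the lattice $4b(\mathbb Z_{\ge1}\times\mathbb Z_{\ge0})$ along successive L-shaped shells about this point, alternating direction. Round each corner by an arc of radius $2b$. The resulting unit-speed curve $\Gamma$ satisfies $|\Gamma(t)|\le C\sqrt{bt}$.

Its $b$-neighborhood in $z_1\ge0$ is an embedded strip made of rectangles and annular sectors. Arc length $t$ and signed distance $p_1$ are locally 2-Lipschitz on the strip. It meets $z_1=0$ only at $t=0$, where $p_1=z_2$. For $d=4$, also put $p_2=z_3$. Write $p=(p_i)_{i<m}$.

*A random sheet.* Let $\ell$ range over the $J$ powers of two in $[1,T]$. Let $\omega=(\omega_{i,\ell,\nu})$ have independent uniform entries on $[-1/2,1/2]$, independent of $\theta$. Define
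$$
H_i(y,t)=\frac1J\sum_\ell\ \sum_{\nu\in\mathbb Z\times\mathbb Z_{\ge1}}\ell^{\beta_i}\,\omega_{i,\ell,\nu}\,\varphi\big((y,t)/\ell-\nu\big).
$$
The map $H$ is Lipschitz with an absolute constant. The tents of scale $\ell$ sum to $1\wedge t/\ell$. Consequently,
$$
H(y,0)=0,\qquad|H_1|\le b/2,\qquad|H_i(y,t)|\le(t\wedge T)^{\beta_i}\le1+\sqrt{bt}.
$$

Put $g=\chi(p-H(y,t))$ over the strip, and $g=e_1$ elsewhere in $z_1\ge0$. For large $w$, the field equals $e_1$ near the sides of the strip. Thus $G_\omega$ is a base field of unit norm.

Let $\mathcal S_\omega$ be the *sheet* of points over the strip with $|p-H(y,t)|<1$. Then
$$
\langle g,z\rangle_-\le1\ \text{ off }\mathcal S_\omega,\qquad\langle g,z\rangle_-^2\le|z|^2\le C(1+bt)\ \text{ on }\mathcal S_\omega. \tag{E.2}
$$

*The coupling.* Define the wedge
$$\mathcal W=\{(y,t):t\ge(T/w)|y-\vartheta|\}.$$
Obtain $\omega'$ by redrawing every coefficient whose tent is supported in $\mathcal W$, and let $H'$ be the resulting function. Given $\theta$, the pair $(\omega,\omega')$ is exchangeable and each member has the original law. This proves property 1.

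Since $H=H'$ outside $\mathcal W$, we have $|G-G'|^2\le D+D'$ with
$$
D=4\cdot\mathbf 1\{x\in\mathcal S_{\omega'},\ (y,t)\in\mathcal W\},\qquad D'=4\cdot\mathbf 1\{x\in\mathcal S_\omega,\ (y,t)\in\mathcal W\}.
$$

Fix $x$ over the strip and put $\lambda=t-(T/w)u$. Suppose $\lambda\ge4$, and take the largest available scale $\ell\le\lambda/4$. Because $T\le w$, every tent of that scale that is nonzero at $(y,t)$ is supported in $\mathcal W$. One of them has value at least $1/4$ there.

Condition on $\omega$, on $\theta$ and on all redrawn coefficients except those of this tent. The coordinates $H_i'(y,t)$ are then independent, with densities at most $4J\ell^{-\beta_i}$. Hence $x\in\mathcal S_{\omega'}$ with conditional probability at most $(8J)^{m-1}/\ell$. Using the trivial bound for $0\le\lambda<4$, we obtain
$$
\mathbb E[D(x)\mid\omega,\theta]\le CJ^2\Big(\frac1{1+\lambda}+\frac1T\Big)\mathbf 1\{\lambda\ge0\}.
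$$
Given $\omega$, the variable $\lambda$ has density at most $1/T$. Therefore $\mathbb E[D(x)\mid\omega]\le CJ^3/T$. Exchangeability gives the same bound for $D'$ given $\omega'$. This proves property 2.

Finally, a point of $\mathcal S_\omega$ outside the wedge has $bt\le bTu/w=wu/T$. By (E.1) and (E.2),
$$
a_{G,\theta}^2\le D'+C(1\wedge u^{-2})+C\Big(1\wedge\frac{w}{Tu}\Big).
$$
By (D.3) and property 1, the last two terms have conditional mean at most $CT^{-1}\log w$ given $\omega'$. This proves property 3 and completes the proof of Proposition 10. ∎
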